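\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb Q}\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Z}{\mathbb Z}\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\A}{\mathbb A}\newcommand{\bL}{\mathbb L}\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}
\newcommand{\m}{\mathfrak m}\newcommand{\fp}{\mathfrak p}\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}\newcommand{\fb}{\mathfrak b}\newcommand{\fa}{\mathfrak a}
\newcommand{\bq}{\mathbf q}\newcommand{\Fl}{\mathscr F\!\ell}
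\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{facts}[theorem]{Facts}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Maximal monodromy and equalities of $\cL$-invariants for $\GL(n)$}
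\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a $p$-ordinary regular algebraic cuspidal automorphic representation of $\GL_n(\A_\Q)$ whose component at $p$ is Steinberg. We prove that the automorphic and Fontaine--Mazur $\cL$-invariants of $\pi$ agree at every simple root, in every degree and for every sign. Barrera Salazar--Graham--Williams obtained this under the non-abelian Leopoldt conjecture and three further hypotheses. We need none of the four, and assume nothing about $p$ or the Galois image.

The main step is to show that the $p$-adic Galois representation of $\pi$ is irreducible on every open subgroup and has monodromy of maximal rank at $p$. We deduce Gehrmann's conjecture on independence of degree and sign for such $\pi$, and the Greenberg--Benois exceptional zero conjecture for $\GL(3)$ in this setting.
\end{abstract}

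\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and an integer $n\geq2$. A regular algebraic cuspidal automorphic representation (RACAR) of $\GL_n$ which is ordinary and Steinberg at $p$ has two families of $\cL$-invariants, one defined by its Galois representation and one by $p$-arithmetic cohomology. We prove that they coincide. This rests on a theorem about the Galois representation itself, which we state first.

\subsection{Irreducibility and monodromy}

Let $F$ be a totally real field in which $p$ splits completely. Let $\pi$ be a RACAR of $\GL_n(\A_F)$ of trivial weight, with $\pi_v$ the Steinberg representation for all $v|p$, and let $\rho_\pi$ be its $p$-adic Galois representation. Write $\omega$ for the cyclotomic character. By work of A'Campo--Hevesi--Thorne--Whitmore \cite{AHTWa} (see Facts \ref{facts}), for $v|p$ we have
\begin{equation}\label{eq:shape}
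\rho_\pi|_{G_{F_v}}\sim\begin{pmatrix}1&*_1&\cdots&*\\&\omega^{-1}&\ddots&\vdots\\&&\ddots&*_{n-1}\\&&&\omega^{1-n}\end{pmatrix}.
\end{equation}

\begin{theoremx}\label{thmA}
For $F$ and $\pi$ as above:
\begin{itemize}
\item[(i)] $\rho_\pi$ is absolutely irreducible on every open subgroup of $G_F$;
\item[(ii)] for all $v|p$ and $1\leq c\leq n-1$, the extension $*_c$ is non-crystalline.
\end{itemize}
In particular $\rho_\pi$ satisfies local-global compatibility at $v|p$, including the monodromy operator.
\end{theoremx}

For essentially self-dual $\pi$, compatibility of the monodromy is known from the geometry of Shimura varieties; see \cite{Car14}. In general, \cite{AHTWa} bounds the monodromy only from above, which gives no information when $\pi_v$ is Steinberg. Irreducibility without self-duality is known for $n=3$ \cite{BH} and $n=4$ \cite{Sha26}.

\subsection{The equality of $\cL$-invariants}

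Now take $F=\Q$, and put $\ell=\lfloor(n-1)/2\rfloor$. If $\pi_p$ is Steinberg, then $\pi$ is $p$-ordinary exactly when its weight is trivial. For $1\leq c\leq n-1$ there are two kinds of subspaces of $\Hom_{\rm cts}(\Qp^\times,L)$, where $L$ is a $p$-adic coefficient field:
\begin{itemize}
\item the \emph{Fontaine--Mazur $\cL$-invariant} $\bL_c^{\rm FM}(\pi)$, which is the annihilator of $*_c$ under local duality;
\item Gehrmann's \emph{automorphic $\cL$-invariants} $\bL_c^{r,\varepsilon}(\pi)$ \cite{Geh21}, one for each degree $0\leq r\leq\ell$ and each admissible sign $\varepsilon$.
\end{itemize}

\begin{theoremx}\label{thmB}
Let $\pi$ be a $p$-ordinary RACAR of $\GL_n(\A_\Q)$ with $\pi_p$ the Steinberg representation. Then for all $1\leq c\leq n-1$, all $0\leq r\leq\ell$ and all admissible signs $\varepsilon$,
\[
\bL_c^{r,\varepsilon}(\pi)=\bL_c^{\rm FM}(\pi).
\]
This space is a line not containing $\ord_p$, so the scalar $\cL$-invariants are defined and equal.
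\end{theoremx}

Barrera Salazar, Graham and Williams \cite[Thm.\ B]{BGW26} proved this assuming:
\begin{itemize}
\item[(a)] the non-abelian Leopoldt conjecture for $\pi$;
\item[(b)] that the Hida family through $\pi$ has a tangent direction which is not parabolic at $c$;
\item[(c)] that $p>2n$ and $\overline\rho_\pi$ is irreducible and decomposed generic;
\item[(d)] that $*_c\neq0$.
\end{itemize}
They had earlier treated the bottom degree for $n=3$ \cite{BGW25}. Groups with discrete series were studied by Ding \cite{Din19} and Gehrmann--Rosso \cite{GR22}. Theorem \ref{thmB} removes all of (a)--(d). Its right-hand side does not involve $r$ or $\varepsilon$, so we obtain:

\begin{corollaryx}
Conjecture A of \cite{Geh21} holds for $\pi$: the space $\bL_c^{r,\varepsilon}(\pi)$ has codimension one, and is independent of $r$ and $\varepsilon$.
\end{corollaryx}

\begin{remark}
We prove (d), but not (a) or (b). What we prove and use are analogues of (a) and (b) for Hida families enlarged by Taylor--Wiles primes. Like Scholze's construction of Galois representations for torsion classes over totally real fields \cite{Sch15}, and hence like \cite{BGW26}, our results rely on Arthur's classification for symplectic groups \cite{Art13}.
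\end{remark}

\subsection{Applications}

Theorem B of \cite{BGW25} is an unconditional exceptional zero formula for $\GL_3$, in terms of the automorphic $\cL$-invariants. The Fontaine--Mazur $\cL$-invariants of a symmetric power are those of the modular form (see \cite[\S1.3]{BGW26}). Theorem \ref{thmB} therefore gives:

\begin{corollaryx}
\begin{itemize}
\item[(i)] For $n=3$, the Greenberg--Benois conjecture, as stated in \cite[Conj.\ 1.1.4]{BGW25}, holds for both $p$-adic $L$-functions of $\pi$, with no hypothesis on $p$, on $\overline\rho_\pi$ or on deformations of $\pi$.
\item[(ii)] The symmetric power functoriality of automorphic $\cL$-invariants in \cite[Thm.\ D]{BGW26} holds for all $n$ without the non-abelian Leopoldt conjecture.
\end{itemize}
\end{corollaryx}

\subsection{Method}

In \S\ref{sec:lgc} we prove local-global compatibility for ordinary torsion classes over $F$, with no residual hypothesis. We use the degree shifting of \cite{ACC}, carried out over $\Q$ under (c) in \cite{BGW25}. The idea of treating Eisenstein ideals by interior cohomology and induction on $n$ is from \cite{AHTWa}, which works over imaginary CM fields (see \cite{Hev26} for places away from $p$). Genericity is avoided by adapting the vanishing theorem of Caraiani--Gulotta--Johansson \cite{CGJ}.

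In \S\ref{sec:patch} we patch the Hida family following Calegari--Geraghty \cite{CG18}, in the characteristic zero style of \cite{Pan22,NT23,AHTWb}. This gives a lower bound for its dimension. In \S\ref{sec:selmer} we obtain upper bounds from Galois cohomology, at arbitrary points of the family, where the Galois representation may be reducible or induced.

These bounds prove Theorem \ref{thmA} in \S\ref{sec:mono}. At an irreducible point, a crystalline $*_c$ would force the family to contain a locus that is too large. The remaining points have codimension at least two after a base change, a device going back to Skinner--Wiles \cite{SW99} and Thorne \cite{Tho15}. Maximal monodromy then extends across them, and this contradicts the Jacquet--Shalika bound. In \S\ref{sec:bcgs} we deduce Theorem \ref{thmB} from two Benois--Colmez--Greenberg--Stevens (BCGS) formulae, following the strategy of \cite{GR22,BGW26} in the patched family.

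\section{\texorpdfstring{$\cL$}{L}-invariants}

Throughout, $F$ and $\pi$ are as in Theorem \ref{thmA}, and we use the following notation.
\begin{itemize}
\item $g=[F:\Q]$, $F_p=F\otimes\Qp$ and $\ell=g\lceil n/2\rceil-1$.
\item $L/\Qp$ is a sufficiently large finite extension, with integers $\cO$. We fix $\overline\Q_p\cong\mathbb C$, and write $\rho=\rho_\pi$.
\item $G_v$ is the decomposition group at $v$. We identify its characters with characters of $F_v^\times$, matching uniformisers with geometric Frobenius elements. Thus $\omega(x)=x|x|$ if $v|p$, and $\omega(x)=|x|$ otherwise.
\item In a split group, $B=TN$ is the standard Borel subgroup and $\overline B=T\overline N$ is its opposite.
\item $K^p$ is the Whittaker new level of $\pi$, and $\varepsilon$ is an admissible sign for $\pi$.
\end{itemize}

\begin{facts}\label{facts}
\begin{itemize}
\item[(A)] Let $\sigma$ be a RACAR of $\GL_m(\A_F)$. Then $\rho_\sigma$ is de Rham at $p$, with the Hodge--Tate weights predicted by $\sigma_\infty$. At every finite $v$, its Weil--Deligne representation has the same semisimplification as ${\rm rec}(\sigma_v|\det|^{(1-m)/2})$. This follows by quadratic base change from \cite{HLTT,Var24} and \cite[Thm.\ 1.2.1]{AHTWa}.
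\item[(B)] Suppose a de Rham representation of $G_{\Qp}$ has distinct Hodge--Tate weights, and these are also its Frobenius slopes. By weak admissibility it is upper triangular, with the weights increasing down the diagonal. With (A), this gives \eqref{eq:shape}.
\item[(C)] If $\pi_w$ is unramified and $w\nmid p$, each eigenvalue $\alpha$ of $\rho({\rm Frob}_w)$ satisfies $q_w^{(n-2)/2}<|\alpha|<q_w^{n/2}$ \cite{JS81}.
\item[(D)] The Hecke eigensystem of $\pi$ occurs only in cuspidal cohomology, in $\ell+1$ consecutive degrees $q,\dots,q+\ell$. If $F=\Q$, then at level $K^p{\rm Iw}$ and sign $\varepsilon$ its multiplicity in degree $q+r$ is $\binom\ell r$ (see \cite[\S3]{BGW26}).
\end{itemize}
\end{facts}

\subsection{Fontaine--Mazur $\cL$-invariants}

By Kummer theory, a class in $H^1(\Qp,L(1))$ has coordinates $(a,b)$, given by applying $\ord_p$ and $\log_p$. It is crystalline if and only if $a=0$. The space $\bL_c^{\rm FM}(\pi)$ consists of the homomorphisms which kill $*_c$. We need the following form of the Galois BCGS formula.

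\begin{lemma}\label{lem:bcgs}
Let $R$ be a complete Noetherian local $L$-algebra, and let $\xi=\exp(Y\ord_p+X\log_p)$ with $X,Y\in\m_R$. For finite $R$-modules $M$ there is a functorial identification
\[
H^1(\Qp,M(\omega\xi))=\{(a,b)\in M^2:aY+bX=0\},
\]
which gives the coordinates above when $\xi=1$.
\end{lemma}

\begin{proof}
We may take $R=L[\![X,Y]\!]$. Galois cohomology is computed by a perfect complex, compatibly with base change. Since $L(1)$ has $h^0=0$, $h^1=2$ and $h^2=1$, a minimal model is $R^2\to R$, in degrees $1$ and $2$. Modulo $\m_R^2$ the differential is cup product with $Y\ord_p+X\log_p$, that is, $(a,b)\mapsto\pm(aY+bX)$. A change of basis congruent to the identity makes this formula exact.
\end{proof}

\subsection{Automorphic $\cL$-invariants}

Let $G=\GL_n$. For a $G(F_p)$-module $D$, let $\cA(D)$ be the space of functions $G(\A_{F,f}^p)/K^p\to D$, with its usual action of $G(F)$ twisted by $\varepsilon$. For a representation $V$ of $G(F_p)$ with continuous dual $V^*$, put
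\[
H^j(V)=H^j(G(F),\cA(V^*)).
\]
We write $H^j(V)_\pi$ for the localisation at the Hecke eigensystem of $\pi$.

For the rest of this section $F=\Q$. Let $I$ be the continuous induction of the trivial character of $\overline B$, and $\St$ its Steinberg quotient. Let $i_c\subset I$ be the induction from the parabolic whose Levi has the single simple root $\alpha_c$. Superscripts ${\rm sm}$ and ${\rm la}$ denote the smooth and locally analytic versions, and $v_c$ is the generalised Steinberg quotient of $i_c^{\rm sm}$.

For $\lambda\in\Hom_{\rm cts}(T(\Qp),L)$, the representation $\Ind_{\overline B}^G(1+\epsilon\lambda)$ over $L[\epsilon]$ is an extension of $I$ by itself. Pulling back and pushing out gives
\begin{equation}\label{eq:E}
0\to\St\to E_c(\lambda)\to i_c\to0 .
\end{equation}
The locally analytic version of \eqref{eq:E} is pulled back from a class in $\Ext^1(v_c,\St^{\rm la})$ which depends only on $\mu=\lambda\circ\alpha_c^\vee$ \cite[\S2.4]{Geh21}. Cup product with this class gives
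\[
\Upsilon_\mu\colon H^j(\St^{\rm sm})\cong H^j(\St)\to H^j(\St^{\rm la})\to H^{j+1}(v_c).
\]
By definition, $\bL_c^{r,\varepsilon}(\pi)$ is the set of $\mu$ for which $\Upsilon_\mu$ vanishes on the $\pi$-part in degree $q+r$. It does not contain $\ord_p$ \cite[Prop.\ 3.14]{Geh21}, so it has dimension at most one.

The next criterion is a variant of \cite[Lem.\ 2.2]{GR22}.

\begin{lemma}\label{lem:crit}
If the connecting maps $H^j(\St)_\pi\to H^{j+1}(i_c)_\pi$ of \eqref{eq:E} vanish for all $j$, then $\lambda\circ\alpha_c^\vee\in\bL_c^{r,\varepsilon}(\pi)$ for all $r$.
\end{lemma}

\begin{proof}
The connecting map and $\Upsilon_\mu$ induce the same map to $H^{j+1}(i_c^{\rm sm})_\pi$. So it suffices to show that $H^\bullet(v_c)_\pi\to H^\bullet(i_c^{\rm sm})_\pi$ is injective.

For $V$ smooth of finite length, $H^\bullet(V)_\pi$ is computed by $R\Hom(V,\Pi)$, where the complex $\Pi$ computes the $\pi$-part of cohomology at infinite level at $p$. The cohomology groups of $\Pi$ are sums of copies of $\St^{\rm sm}$, and $\Ext^i(\St^{\rm sm},\St^{\rm sm})=0$ for $i\geq2$. Hence $\Pi$ is a sum of shifts of $\St^{\rm sm}$.

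The Ext groups for $\GL_n$ are those for ${\rm PGL}_n$ tensored with $H^\bullet(\Z,L)$. For ${\rm PGL}_n$, the theorem of Dat and Orlik (see \cite[\S2.3]{Geh21}) says that $\Ext^\bullet(v_c,\St^{\rm sm})$ lives in degree $1$. It injects into $\Ext^1(i_c^{\rm sm},\St^{\rm sm})$, because $\St^{\rm sm}$ is not a constituent of $\ker(i_c^{\rm sm}\to v_c)$.
\end{proof}

\begin{remark}
In \cite{BGW26} cohomology is taken with compact supports. This gives the same $\pi$-parts and the same maps $\Upsilon_\mu$, by Fact \ref{facts}(D); see \cite[\S3.6]{Geh21}. Working modulo the centre, as in \cite{Geh21}, removes a tensor factor $H^\bullet(\Z,L)$ throughout. Neither change affects the vanishing of $\Upsilon_\mu$ in all degrees, which is what we shall prove.
\end{remark}

\section{Ordinary cohomology and local-global compatibility}\label{sec:lgc}

\subsection{Statement}

In this section $G$ is either $\widetilde G=\Sp_{2n}$ or a product of general linear groups over $F$. Its locally symmetric spaces $X_K$ are formed with a maximal compact subgroup at infinity. Let $\Sigma\subset S$ be finite sets of finite places containing those above $p$. Let $N_0\subset N(F_\Sigma)$ be the integral points, and let $T^+\subset T(F_\Sigma)$ be the monoid of $t$ with $tN_0t^{-1}\subset N_0$. Letting $t$ act by $U_t=\sum_{u\in N_0/tN_0t^{-1}}ut$, define
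\[
\cE^j(G)=\Big(\varinjlim_{K_S\supset N_0}H^j(X_{K^SK_S},L/\cO)\Big)\otimes_{\cO[T^+]}\cO[T(F_\Sigma)].
\]
Define $\cE_c^j$ and $\cE_\partial^j$ in the same way, using compact supports and the Borel--Serre boundary.

Let $\mathbb T^S$ be the spherical Hecke algebra over $\cO$. The groups above are unions of finite modules over $\mathbb T^S[T(F_\Sigma)]$, so they are modules over its profinite completion $\bT=\bT(G)$. For $v\in\Sigma$, let $\chi_v=(\chi_{v,1},\dots,\chi_{v,n})$ be the tautological $\bT$-valued character of $T(F_v)$. Define a list $\psi_v=(\psi_{v,i})$ of characters of $G_v$ by
\[
\psi_v=(\chi_{v,i}\,\omega^{1-i})_{1\leq i\leq n}\ \text{ for }\GL_n,\qquad
\psi_v=(\chi_{v,1}\omega^n,\dots,\chi_{v,n}\omega,1,\chi_{v,n}^{-1}\omega^{-1},\dots,\chi_{v,1}^{-1}\omega^{-n})\ \text{ for }\widetilde G.
\]

We need statements modulo nilpotent ideals of uniformly bounded exponent. To express these, let $(S,\Sigma)$ run through a sequence $(S_\nu,\Sigma_\nu)_{\nu\geq1}$ with $\#\Sigma_\nu$ constant. A \emph{point} is an $\cO$-algebra homomorphism $y\colon\prod_\nu\bT_\nu\to\cK$, where $\cK$ is an algebraically closed extension of $L$. It lies in the \emph{support} of a sequence of modules $(M_\nu)$ if it kills $\prod_\nu\Ann(M_\nu)$. Supports are additive in filtrations whose length is bounded independently of $\nu$.

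For $G=\GL_n$, Scholze's theorem \cite[Thm.\ 5.4.1]{Sch15} gives closed ideals $J_\nu\subset\bT_\nu$ and continuous $n$-dimensional determinants of $G_{F,S_\nu}$ valued in $\bT_\nu/J_\nu$. They send Frobenius elements to the Hecke polynomials, and a power of $J_\nu$ depending only on $n$ and $g$ kills every $\cE^j_\nu$. So a point $y$ in the support gives a semisimple representation $r_y$ of $\prod_\nu G_F$. By the Chebotarev theorem, any system of determinants with the same Frobenius polynomials, modulo closed ideals whose product is killed by $y$, gives the same $r_y$. We use the notation $r_y$ in the same sense for $\widetilde G$, with $2n+1$ in place of $n$.

\begin{definition}
The point $y$ is \emph{compatible} if, for every $v=(v_\nu)\in\prod\Sigma_\nu$:
\begin{itemize}
\item[(i)] the constituents of $r_y$ on $\prod G_{v_\nu}$ are the characters $\psi_i=y\circ\psi_{v,i}$;
\item[(ii)] if $v$ is a fixed place above $p$, the ordered product $\prod_i(r_y(\gamma_i)-\psi_i(\gamma_i))$ is zero for all $\gamma_i\in\prod_\nu G_v$.
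\end{itemize}
\end{definition}

When the $\psi_i$ are distinct, (ii) says that $r_y$ is upper triangular with $\psi_1,\psi_2,\dots$ down the diagonal. As $r_y$ is semisimple, both conditions are identities between values of the determinant. They are therefore preserved under specialisation.

\begin{theorem}\label{thm:lgc}
Every point in the support of $\cE^j(\GL_n)$ is compatible.
\end{theorem}

By the Hochschild--Serre spectral sequence we may enlarge the sets $S_\nu$ in the proof. In particular the tame levels below can be taken sufficiently small.

\subsection{Vanishing above the middle degree}

Let $d=gn(n+1)/2$ be the complex dimension of the spaces $\widetilde X_K$ for $\widetilde G$. Let $K(p^2)\subset\widetilde G(F_p)$ be the principal congruence subgroup.

\begin{proposition}\label{prop:van}
Let $H=B(F_p)\cap K(p^2)$. For sufficiently small tame level $\widetilde K^p$ and $i>d$,
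\[
\varinjlim_{K_p\supset H}H^i_c(\widetilde X_{\widetilde K^pK_p},\mathbb F_p)=0.
\]
\end{proposition}

For unipotent $H$ this is the main theorem of \cite{CGJ}. We follow that proof, with one additional lemma.

\begin{lemma}\label{lem:affine}
Let a torsion-free compact $p$-adic analytic group $H_2$ act continuously on $\Qp$ by maps $z\mapsto az+b$ with $a\in1+p^2\Zp$. Let $H_1$ be the stabiliser of $0$, and $V$ a smooth $\mathbb F_p[H_2]$-module. If $H^i(H_1,V)=0$ for $i>e$, then $H^i(H_2,V)=0$ for $i>e+1$.
\end{lemma}

\begin{proof}
Replace $V$ by its derived invariants under the kernel of the action. Then $V$ is a bounded complex, $H_2$ is torsion-free pro-$p$ of dimension at most $2$, and $H_1$ is trivial or $\Zp$. The group $H^i(H_1,V)$ surjects onto $H^i(V)^{H_1}$, so $H^i(V)=0$ for $i>e$. This suffices if $\dim H_2\leq1$. Otherwise $H_1\cong\Zp$, and by Poincar\'e duality $H^{e+2}(H_2,V)=H^e(V)_{H_2}$. This is a quotient of $H^e(V)_{H_1}=H^{e+1}(H_1,V)=0$.
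\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:van}]
Our spaces are connected components of Shimura varieties of Hodge type, for the subgroup of ${\rm Res}_{F/\Q}{\rm GSp}_{2n}$ with similitude in $\mathbb G_m$. It is enough to treat the latter. We use their compactifications over a complete algebraically closed field $C$, as in \cite[\S3]{CGJ}, and write $j$ for the inclusion of the interior. At infinite level there is the Hodge--Tate period map $\pi_{\rm HT}$ to the $d$-dimensional variety $\Fl$ of $F$-stable Lagrangians. Put $\mathscr M=\m_C\otimes\pi_{{\rm HT},*}\,j_!(\cO^+/p)$, a smooth equivariant sheaf on $|\Fl|$.

On an affinoid perfectoid space with Zariski-closed boundary, the higher cohomology of $j_!(\cO^+/p)$ is almost zero. So by \cite[Thms.\ 4.1.1, 4.2.1]{Sch15} and Hochschild--Serre, the groups in question, tensored with $\m_C/p\m_C$, are computed by $R\Gamma(H,R\Gamma(|\Fl|,\mathscr M))$. There is a Leray spectral sequence converging to them, with terms $H^a(|\Fl|/H,\mathscr R^b)$. The stalk of $\mathscr R^b$ at the orbit of $x$ is $H^b(H_x,\mathscr M_x)$, where $H_x$ is the stabiliser.

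The space $|\Fl|/H$ is spectral. The Schubert cells of dimension at most $k$ have closed image of Krull dimension $k$, hence of cohomological dimension at most $k$ \cite{Sch92}. It therefore suffices to show that
\begin{equation}\label{eq:stalk}
H^b(H_x,\mathscr M_x)=0\quad\text{for }b>d-k,\text{ if $x$ lies in a Schubert cell of dimension }k.
\end{equation}

Let $x_0$ be the $T$-fixed point of the cell. Let $P'$ be the stabiliser of the $T$-stable Lagrangian complementary to $x_0$. The cell lies in the affine space of Lagrangians transverse to this complement, and $B\cap P'$ has codimension $d-k$ in $B$. Put $H'=H_x\cap P'$. We claim that $H^b(H',\mathscr M_x)=0$ for $b>0$.

A central element of the Levi of $P'$ contracts the affine space to $x_0$, and its conjugation action keeps $H'$ integral. So we may assume $x$ is as close to $x_0$ as we wish. For small rational neighbourhoods $U$ of $x$, the set $\pi_{\rm HT}^{-1}(U)$ is then a rational subset of the anticanonical locus attached to $P'$ (see the proof of \cite[Thm.\ 3.3.18]{Sch15}). This locus is affinoid perfectoid at the level of any closed subgroup of $H'$. Indeed this holds for the Siegel variety at level $\Gamma_0(p^\infty)$ \cite[Cor.\ 3.2.19]{Sch15}, and it passes to towers finite over that one \cite[Lem.\ 5.10]{HJ23}.

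We may take $U$ to be $H'$-stable. As $\pi_{\rm HT}^{-1}(U)$ comes from a rational subset at finite level, its image at the level of a small open normal subgroup of $H'$ is affinoid perfectoid. Its image at level $H'$ is a quotient of this by a finite group, so is affinoid perfectoid too \cite[\S2.1 and Prop.\ 3.2.2]{CGJ}. By Hochschild--Serre, $H^b(H',\mathscr M(U))=0$ for $b>0$. The claim follows on shrinking $U$.

Finally, choose a chain $B\cap P'=TN^{(0)}\subset\dots\subset TN^{(d-k)}=B$, where $N^{(i-1)}$ is normal in $N^{(i)}$ and the quotient is a root group. Then $TN^{(i)}$ acts on $TN^{(i)}/TN^{(i-1)}\cong\mathbb A^1$ by affine maps. Applying Lemma \ref{lem:affine} to the groups $H_x\cap TN^{(i)}$ in turn gives \eqref{eq:stalk}.
\end{proof}

\begin{corollary}\label{cor:van}
We have $\cE^{d-1}(\widetilde G)=0$. Moreover $\cE_c^d(\widetilde G)$ is a direct limit, over tame levels, of modules whose Pontryagin duals are finite and torsion-free over $\cO[\![T_1]\!]$, where $T_1=T(F_p)\cap K(p^2)$.
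\end{corollary}

\begin{proof}
Fix a tame level with Iwahori decomposition at the places of $\Sigma$ not above $p$. Localising at those places passes to a direct summand, so we need only consider $p$. By Hida theory, the duals of the ordinary complexes are perfect over $\cO[\![T_1]\!]$. Modulo the maximal ideal they compute the ordinary homology at level $K(p^2)$, with coefficients in the residue field.

With compact supports, this vanishes above degree $d$ by Proposition \ref{prop:van}. Without supports it vanishes below degree $d$, by Poincar\'e duality and the same proposition for $\overline B$. So a minimal model of the first complex lies in homological degrees $\leq d$, and its $d$-th homology embeds in a free module. A minimal model of the second lies in degrees $\geq d$.
\end{proof}

\begin{lemma}\label{lem:middle}
For every point $y$ in the support of $\cE_\partial^{d-1}(\widetilde G)$, the representation $r_y$ exists and $y$ is compatible.
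\end{lemma}

\begin{proof}
By Corollary \ref{cor:van}, $\cE_\partial^{d-1}\subset\cE_c^d$. Call a homomorphism $\bT_\nu\to\overline\Q_p$ \emph{classical} if it occurs in the ordinary part of some $H_c^d(\widetilde X_K,V_\lambda)$, with $V_\lambda$ an irreducible algebraic representation. Let $\fa_\nu$ be the intersection of the kernels of the classical homomorphisms.

By induction over the Borel--Serre strata, $\varinjlim_KH_c^d(\widetilde X_K,V_\lambda)$ has a filtration of bounded length whose graded pieces are subquotients of sums of representations $\Ind\sigma_f$. Here $\sigma$ is a discrete automorphic representation of a Levi subgroup, and $\Ind\sigma$ has the infinitesimal character of $V_\lambda^\vee$. The Jacquet modules of these at $\Sigma_\nu$ have bounded dimension. So some power $\fa_\nu^e$, with $e$ independent of $\nu$, $\lambda$ and $K$, kills all the classical ordinary cohomology. Dominant weights are Zariski dense, so by Hida's control theorem and the torsion-freeness in Corollary \ref{cor:van}, $\fa_\nu^e$ kills $\cE_c^d$.

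By \cite{MW89,Art13}, $\Ind\sigma$ transfers to an isobaric sum of cuspidal representations of general linear groups, of total rank $2n+1$. The transfer respects infinitesimal characters and the parameters of principal series \cite{Moe09}. As the infinitesimal character is regular and integral, each summand is a RACAR up to twist. Fact \ref{facts}(A) now attaches a Galois representation to each classical homomorphism, with constituents $\psi_{v,i}$ at the places $v\in\Sigma_\nu$ not above $p$. At $v|p$, ordinarity says that the Frobenius slopes are the Hodge--Tate weights. By Fact \ref{facts}(B), the representation is then upper triangular with diagonal $\psi_v$. By compactness and Chebotarev, these representations glue to a determinant valued in $\bT_\nu/\fa_\nu$ satisfying the required identities.
\end{proof}

\subsection{The boundary}

Let $P=MU$ be a standard parabolic of $G$, and $X_P$ the corresponding boundary stratum. Consider the Borel subgroups $B'=wBw^{-1}$ of $G_{F_\Sigma}$ which contain $T$ and satisfy $B'\cap M=B\cap M$. Put $l(B')=\dim_{\Qp}(U\cap B')(F_p)$. The following computation is due to Hauseux \cite{Hau18}; compare \cite[\S5.3]{ACC}.

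\begin{lemma}\label{lem:stratum}
The module $\cE^j(X_P)$ has a filtration with one graded piece for each $B'$, obtained from $\cE^{j-l(B')}(M)$ by parabolic induction at $S\smallsetminus\Sigma$. On this piece $\bT(G)$ acts through a map $s_{B'}\colon\bT(G)\to\bT(M)$. It is the unnormalised Satake transform outside $S$, and it sends $w\chi$ to $\chi\prod_\alpha(\omega\circ\alpha)^{-1}$, where $\alpha$ runs over the roots in $U\cap B'$. The same holds with compact supports, compatibly with $\cE_c^j\to\cE^j$.
\end{lemma}

\begin{proof}
At infinite level at $S$ the nilmanifold fibres of $X_P\to X^M$ are acyclic. So the cohomology complex of $X_P$ is $\Ind_P^G\Pi$, where $\Pi$ is the complex for $M$ (see \cite[\S5.4]{ACC}). Filter it by the Bruhat cells $PwB$ at $\Sigma$.

The monoid $T^+$ contracts the cell $PwB$ into $PwN_0$. After localising we may thus restrict to sections supported on $PwN_0$. By Shapiro's lemma, their $N_0$-cohomology is $R\Gamma(wN_0w^{-1}\cap P,\Pi)$. A class here extends to $wKw^{-1}\cap P$ for a small compact open $K\supset N_0$. It then lifts to a class supported on $PwK$, so the spectral sequence of the filtration degenerates.

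The group $U_w=wN_0w^{-1}\cap U$ acts trivially on $\Pi$. With coefficients in $\Z/p^m$, the operators $U_t$ for strictly dominant $t$ are nilpotent on $H^i(U_w)$ for $i<l(B')$ \cite{Hau18}. On the top cohomology, which is in degree $l(B')$, the element $t$ acts by $\prod\omega(\alpha(t))^{-1}$. The Hochschild--Serre spectral sequence gives the result.
\end{proof}

The lemma has the following effect on parameters. For $G=\GL_n$, the map $s_{B'}$ sends the Hecke polynomials to those of a sum of cyclotomic twists of the representations for the factors of $M$. It sends $\psi_v$ to a shuffle of the lists for the factors, with the same twists. For the Siegel parabolic of $\widetilde G$, it sends the Hecke polynomials to those of
\begin{equation}\label{eq:siegel}
r\omega^{-1}\oplus1\oplus(r\omega^{-1})^\vee .
\end{equation}
It sends $\psi_v$ to a list made of the $\psi_{v,i}\omega^{-1}$, in their original order, interspersed with $1$ and their inverses. In this case $l(B')$ takes every value from $0$ to $d$.

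\begin{proof}[Proof of Theorem \ref{thm:lgc}]
We use induction on $n$. Suppose first that $y$ is in the support of some $\cE^i_\partial(\GL_n)$. By Mayer--Vietoris, it is in the support of one of the graded pieces of Lemma \ref{lem:stratum}. We may replace $y$ by a minimal prime of this support. It then extends to a point in the support for the proper Levi subgroup $M$, which restricts to points in the supports for the factors of $M$. These are compatible by induction. Compatibility is preserved by direct sums and shuffles, so $y$ is compatible.

Otherwise, $y$ is in the support of the image of $\cE_c^j\to\cE^j$. Here $j\leq d-1$, which is the dimension of the spaces for $\GL_n$. Let $P$ be the Siegel parabolic, and choose $B'$ with $j+l(B')=d-1$. As $X_P$ is open in the boundary, the map $\cE_c^{d-1}(X_P)\to\cE^{d-1}(X_P)$ factors through $\cE^{d-1}_\partial(\widetilde G)$. By Lemma \ref{lem:stratum}, $y\circ s_{B'}$ lies in the support of $\cE^{d-1}_\partial(\widetilde G)$. It is compatible by Lemma \ref{lem:middle}, and its representation is \eqref{eq:siegel} with $r=r_y$. In particular the constituents of $r_y$ at $v=(v_\nu)$ are characters $\phi_1,\dots,\phi_n$.

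It remains to separate $r_y$ from its dual. Fix an odd prime $k>4n^2g$. Choose characters $\theta_\nu$ of $G_F$ of order $k$ which are unramified at $\Sigma_\nu$ and non-trivial on $G_{v_\nu}$; Dirichlet characters composed with the norm will do. Enlarge $L$ and $S_\nu$ accordingly. Cup product with $\theta_\nu\circ\det$ shows that the twists of $y$ by powers of $\theta=(\theta_\nu)$ also lie in the support, and twisting does not affect compatibility. After such a twist we may assume that $\xi\xi'\neq\omega^2$ for all $\xi,\xi'\in\{\phi_i,\psi_i\}$. Apply the preceding argument to the twisted point. Comparing constituents in \eqref{eq:siegel} gives $\{\phi_i\}=\{\psi_i\}$ as multisets.

For $v|p$, the product of the augmentation ideals of all $2n+1$ characters, in order, kills $r_y\omega^{-1}$. The ideal of a character which is not a constituent acts surjectively on every submodule, so it can be deleted from the product. This leaves condition (ii).
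\end{proof}

Theorem \ref{thm:lgc} also holds for cohomology twisted by a sign $\varepsilon$. To see this, twist by a quadratic character of $G_F$ with signature $\varepsilon$.

\section{Patched Hida families}\label{sec:patch}

From now on $G=\GL_n$. Let $F'/F$ be the finite extension cut out by the component group of the Zariski closure of the image of $\rho$. Let $S$ contain the places above $p\infty$ and those where $\pi$ ramifies. Fix a lattice in $\rho$, and a finite Galois extension $F_0/F$, unramified outside $S$, which contains $F'(\mu_{2p})$ and trivialises $\overline\rho$. Take $L$ to contain the eigenvalues of all $\rho(\gamma)$. Fix a non-principal ultrafilter $\cU$ on the indices $\nu$. Limits, and the phrase `almost all', refer to $\cU$.

\subsection{Taylor--Wiles primes}

A \emph{Taylor--Wiles prime} is a sequence $\bq=(\mathfrak q_\nu)$ of places outside $S$ which split in $F'$, whose norms tend to $1$ in $\Zp$, and such that $\lim\rho({\rm Frob}_{\mathfrak q_\nu})$ has distinct eigenvalues. We fix an ordering $\alpha_{\bq,1},\dots,\alpha_{\bq,n}$ of these. Let $Q$ be a set of $s$ Taylor--Wiles primes whose $\nu$-th terms are distinct, forming a set $Q_\nu$. We apply \S\ref{sec:lgc} with $S_\nu$ the finite places in $S\cup Q_\nu$, and $\Sigma_\nu=\{v|p\}\cup Q_\nu$.

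Let $G_\nu$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F_0$ unramified outside $S\cup Q_\nu$. By class field theory, these groups have boundedly many generators. Let $G_\nu^{(k)}$ be the Frattini series of the pro-$p$ subgroup fixing $F_0$, and put
\[
\Gamma=\Gamma_Q=\varprojlim_k\ \prod\nolimits_\cU G_\nu/G_\nu^{(k)}.
\]
There is a finitely generated extension $\cF$ of ${\rm Gal}(F_0/F)$ by a pro-$p$ group which surjects onto all the $G_\nu$. Then $\Gamma$ is the quotient of $\cF$ by the limits of sequences in the kernels.

The group $\Gamma$ receives maps from $\prod G_\nu$, from $G_v$ for $v\in S$, and from groups $G_\bq=\Zp\times\widehat\Z$, the limits of the tame local Galois groups at $\bq\in Q$. A finite $p$-primary $\Gamma$-module is a $G_\nu$-module for almost all $\nu$, with the same $H^0$ and $H^1$ and the same local conditions. If $Q\subset Q'$, then $\Gamma_Q$ is the quotient of $\Gamma_{Q'}$ by inertia at the new primes.

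\subsection{Patched cohomology}

Let $\Delta=\Zp^{ns}$, with a fixed surjection onto the $p$-part of the torus over the residue fields at $Q_\nu$, for each $\nu$. Let $V$ be a Banach representation of $G(F_p)\times\Delta$ with an invariant unit ball $V^\circ$. We assume that each $V^\circ/p^m$ is smooth, and fixed by an open subgroup of $\Delta$. Define $\cA_\nu$ like $\cA$, but with Iwahori level at $Q_\nu$, twisted so that the diamond operators act through the action of $\Delta$ on $V$. Put
\[
\cH_Q(V)=\Big(\varprojlim_m\ \prod\nolimits_\cU C^\bullet\big(G(F),\cA_\nu(\Hom(V^\circ,\cO/p^m))\big)\Big)[1/p]_{\mathfrak x},
\]
where $C^\bullet$ denotes group cochains. The localisation is defined as follows. The algebra $\mathbb T^S$ acts on the complex. So do the operators $U_{\bq,i}$ attached to a uniformiser in the $i$-th diagonal entry at $\bq$, since away from $p$ the operators $U_t$ are invertible. The prime $\mathfrak x$ is given by the eigensystem of $\pi$ and by $U_{\bq,i}\mapsto\alpha_{\bq,i}$.

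The functor $\cH_Q$ is contravariant and exact. Say $V$ is \emph{of finite type} if $\Delta$ acts trivially and the groups $H^j(G(F),\cA(\Hom(V^\circ,\cO/p)))$ are finite. For $F=\Q$ this holds for $\St$ and $i_c$, by the finite resolutions in \cite[\S2.2]{Geh21}.

\begin{lemma}\label{lem:control}
If $V$ is of finite type, then the natural map $H^j(V)_\pi\to H^j(\cH_Q(V))$ is an isomorphism.
\end{lemma}

\begin{proof}
For $Q=\varnothing$ this follows from finiteness, as $p$-arithmetic groups are of type $FP_\infty$. Now add one prime $\bq$, arguing as in \cite{NT23}. The norms tend to $1$, so in the limit the Iwahori--Hecke algebra at $\bq$ becomes $L[\Z^n\rtimes S_n]$. It acts on the cohomology $M$ before localising at $\bq$, and $M^{S_n}$ is the cohomology without level at $\bq$. By induction $M^{S_n}$ is finite-dimensional, and as an $L[\Z^n]^{S_n}$-module it is supported at the image of $\alpha=(\alpha_{\bq,i})_i$. Since $S_n$ acts freely on the orbit of $\alpha$, \'etale descent gives
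\[
M_\alpha=M^{S_n}\otimes_{L[\Z^n]^{S_n}}L[\Z^n]_\alpha=M^{S_n}.\qedhere
\]
\end{proof}

Let $T_0\subset T(F_p)$ be the maximal compact subgroup. Let $\Lambda=\Lambda_Q$ be the completion of $\cO[\![T_0\times\Delta]\!][1/p]$ at the trivial character. It is a power series ring over $L$ in $gn+ns$ variables. The $gn$ \emph{weight variables} $X_{v,i}$ are normalised so that the universal character of $T_0$ has components $\exp(X_{v,i}\log_p)$.

For a $\Lambda$-module $W$ of finite length, with $L$-dual $W^*$, let $V(W)$ be the completed compact induction of $W^*$ from $T_0\overline N(F_p)$ to $G(F_p)$. Put $\cC(W)=\cH_Q(V(W))$. Left translation gives an action of $T(F_p)$ on this complex, extending that of $T_0$.

Let $t\in T(F_p)$ be strictly dominant. Modulo $p^m$, the space $V(W)$ is the direct limit of the compact inductions from the groups $t^iKt^{-i}$, where $K$ is a deep Iwahori-type subgroup containing $T_0$. The transition maps are given by $U_t$. So at each finite stage $\cC(W)$ computes ordinary cohomology with coefficients in $W$. In particular $V(L)$ is of finite type. By Lemma \ref{lem:control}, the cohomology of $\cC(L)$ is the $\pi$-part of cohomology at level $K^p{\rm Iw}$, on which $T(F_p)$ acts trivially.

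As $\cC(-)$ is exact, $\cC=\cC_Q=\varprojlim_k\cC(\Lambda/\m_\Lambda^k)$ is a complex of complete flat $\Lambda$-modules with $\cC\otimes_\Lambda W=\cC(W)$. By Fact \ref{facts}(D), it is homotopy equivalent to a minimal complex of finite free modules in degrees $[q,q+\ell]$.

Let $\Lambda'=\Lambda[U_1^{\pm1},\dots,U_{gn}^{\pm1}]$, where the $U_i\in T(F_p)$ lift a basis of $T(F_p)/T_0$. Let $W$ be a $\Lambda'$-module of finite length on which the $U_i$ are unipotent. Then $\Ind_{\overline B}^GW^*$ has a Koszul resolution by copies of $V(W)$ (compare \cite{KS12}), whence
\begin{equation}\label{eq:koszul}
\cH_Q(\Ind_{\overline B}^GW^*)\cong\cC\otimes^{\mathbf L}_{\Lambda'}W[-gn].
\end{equation}

\subsection{The patched Hecke algebra}

The cohomology of $\cC(W)$ is obtained by taking the ultraproduct and inverse limit of the finite cohomology groups, and then localising. Indeed $\varprojlim^1$ vanishes, as the ultraproducts are quotients of compact groups. So $\prod\bT_\nu$ acts on $H^\bullet(\cC)$. Approximating by elements of the uncompleted Hecke algebras shows that each element acts as an endomorphism of $\cC$ does.

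Let $A=A_Q$ be the reduced quotient of the finite $\Lambda$-algebra generated by these operators. Let $Z=Z_Q\subset\Spec A$ be the locus where all $X_{v,i}$ vanish.

\begin{proposition}\label{prop:family}
The ring $A$ is local with residue field $L$. It is topologically generated by the values of a continuous pseudocharacter $\tau\colon\Gamma\to A$ lifting $\tr\rho$. For $\fp\in\Spec A$, let $r_\fp$ be the associated semisimple representation. Then:
\begin{itemize}
\item[(i)] every irreducible component of $\Spec A$ has dimension at least $gn+ns-\ell$;
\item[(ii)] for $v|p$, $r_\fp|_{G_v}$ is upper triangular with diagonal $(\chi_{v,i}\omega^{1-i})_i$;
\item[(iii)] on $Z$, the characters $\chi_{v,1},\dots,\chi_{v,n}$ are equal and unramified, for each $v|p$;
\item[(iv)] if $Q\subset Q'$, there is a surjection $A_{Q'}\to A_Q$ compatible with $\tau$ and the $\chi_{v,i}$.
\end{itemize}
\end{proposition}

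\begin{proof}
The finite groups defining $\cC(W)$ are computed from the $\cE^j_\nu$ by a spectral sequence with boundedly many rows. So every prime of $A$ gives a point in the support of $\bigoplus_j\cE^j$.

Let $\cR$ be the complete Noetherian local $\cO$-algebra classifying the following pairs: a determinant of $\cF$ lifting that of $\overline\rho$, and a lift of the residual character of $T(F_p)\times\prod_\bq(\Zp\times\Z)^n$. It surjects onto the local factor of $\bT_\nu/J_\nu$ given by the residual eigensystem \cite[Prop.\ 3.7, Lem.\ 3.8]{Che14}. We get a map $f\colon\prod_\nu\cR\to A$, whose image generates $A$ over $\Lambda$.

We claim that $f$ factors through $\lim\colon\prod_\nu\cR\to\cR$. Choose topological generators $x_1,\dots,x_u$ of $\cR$ which vanish at the point defined by $\rho$ and the $\alpha_{\bq,i}$. By Lemma \ref{lem:control} the corresponding operators are nilpotent on $H^\bullet(\cC(L))$, so the $f(x_i)$ lie in the radical $\m_A$. Hence $f$ modulo $\m_A^k$ factors through $(\prod_\nu\cO)[x_1,\dots,x_u]/(x_1,\dots,x_u)^k$. A sequence in $\cO$ with limit $0$ acts as $0$ on every $\cH_Q(V)$. This proves the claim. It also shows that $A$ is local with residue field $L$, and that $\cR\to A/\m_A^k$ factors through a finite $\cO$-algebra.

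The universal trace therefore gives a continuous pseudocharacter of $\cF$ valued in $A$, and it factors through $\Gamma$. Theorem \ref{thm:lgc} gives (ii), and shows that the constituents of $r_\fp|_{G_\bq}$ are the $\chi_{\bq,i}$. At every place of $\Sigma$ the local characters are distinct modulo $\m_A$. By Hensel's lemma their values lie in the closed subalgebra generated by $\tau$, which is therefore all of $A$.

(i) Let $\fp$ be a minimal prime of $A$, lying over $\fp_0\subset\Lambda$. After completing at $\fp_0$, the prime $\fp$ cuts out a non-zero summand of $\cC$. This is a perfect complex of amplitude at most $\ell$, with cohomology of finite length. So $\fp_0$ has height at most $\ell$ \cite[Lem.\ 6.2]{CG18}.

(iii) Suppose $T_0$ acts trivially on $W$. The natural map from $\cC(W)$ to the patched cohomology at Iwahori level is a $T^+$-equivariant quasi-isomorphism. This holds for $W=L$, and follows in general by d\'evissage. So $H^\bullet(\cC(W))$ is a module over the Iwahori--Hecke algebra at $v$, and all its constituents are the Steinberg character. The generators attached to simple affine reflections satisfy $(T_\sigma+1)(T_\sigma-p)=0$, so they act as $-1$. If $t\in T^+$ has determinant $1$, then $U_t$ is a product of an even number of them, so it acts trivially. Hence $\chi_{v,i}/\chi_{v,i+1}$ acts trivially on the cohomology of $\cC/(X_{v,i})_{v,i}$, whose support is $Z$.

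(iv) By Lemma \ref{lem:control} and d\'evissage, $\cC_Q\simeq\cC_{Q'}\otimes_{\Lambda_{Q'}}\Lambda_Q$. This is equivariant for the Hecke operators away from the new primes, and these generate both rings.
\end{proof}

\section{Selmer groups and dimension bounds}\label{sec:selmer}

Let $\Gamma^0\subset\Gamma$ be the subgroup fixing $F'$, and let $\Gamma^1=\Gamma^0\cap\ker\omega$. By \eqref{eq:shape}, the Zariski closure of $\rho(G_v)$ is connected for $v|p$, so $G_v$ maps into $\Gamma^0$. We fix $\gamma_v\in G_v$ with $\omega(\gamma_v)$ of infinite order. The eigenvalues of $r_\fp(\gamma_v)$ are elements of $A$ which are distinct modulo $\m_A$.

\subsection{Blocks}

For $\fp\in\Spec A$, call the absolutely irreducible constituents of $r_\fp|_{\Gamma^0}$ its \emph{blocks}. They are pairwise non-isomorphic, so $\Gamma$ permutes them. The span $\fl_\fp$ of $r_\fp(\Gamma^0)$ is the product of their endomorphism algebras, and it is a self-dual $\Gamma$-module under conjugation. The trace of a block is integral over $A/\fp$, and specialises to the trace of a subrepresentation of $\rho|_{\Gamma^0}$.

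\begin{lemma}\label{lem:blocks}
\begin{itemize}
\item[(i)] For $v|p$ and $0<a<n$, no $\Gamma^0$-subrepresentation of $r_\fp$ has as its $G_v$-constituents the first $a$ diagonal characters.
\item[(ii)] The identity component of the Zariski closure of $\rho(\Gamma^1)$ contains an element with distinct eigenvalues.
\item[(iii)] The identity component of the Zariski closure of $r_\fp(\Gamma^1)$ is reductive, and acts irreducibly on each block.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By specialising we may assume $r_\fp=\rho$. The determinant of the subrepresentation is a de Rham character of $G_{F'}$, hence is pure. It equals $\omega^{-a(a-1)/2}$ on $G_v$, so its weight is $a(a-1)$. But by Fact \ref{facts}(C), a product of $a$ Frobenius eigenvalues has absolute value greater than $q_w^{a(n-2)/2}\geq q_w^{a(a-1)/2}$.

(ii) Let $H$ be the closure of $\rho(\Gamma^0)$, a connected reductive group. Let $H_1$ be the group in the statement; it contains the derived group of $H$. The centraliser of $\rho(\gamma_v)$ in $H$ is a maximal torus $T_H$, with weights $\mu_i$ satisfying $\mu_i(\gamma_v)=\omega(\gamma_v)^{1-i}$. If (ii) fails, some $\mu_i/\mu_j$ with $i\neq j$ is trivial on $T_H\cap H_1$. It then extends to a character $\xi$ of $H/H_1$, and $\xi(h)$ is a ratio of two eigenvalues of $h$ for all $h\in H$. A power of $\xi\circ\rho$ factors through $\omega(\Gamma^0)$, in which $\omega(\gamma_v)$ generates an open subgroup. So $\xi\circ\rho=\omega^{j-i}$ on an open subgroup. Evaluating at a Frobenius element contradicts Fact \ref{facts}(C).

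(iii) Let $H_\fp$ be the identity component of the closure of $r_\fp(\Gamma^0)$. It is reductive, and contains a power of $r_\fp(\gamma_v)$. So a block is a sum of distinct irreducible $H_\fp$-modules, permuted transitively by $\Gamma^0$. If there are several, some element of $\Gamma^0$ fixes none of them. The trace of the block then vanishes on a coset of a subgroup of finite index, and so does its specialisation to $\rho$. This is impossible, as the coset is Zariski dense in the connected group $H$. So $H_\fp$ acts irreducibly on each block. The group in (iii) lies between $H_\fp$ and its derived group, and the claim follows.
\end{proof}

\subsection{Galois cohomology in families}

Let $R$ be the integral closure of $A/\fp$ in a finite extension $\cK$ of its fraction field, over which $r_\fp$ and its blocks are defined. The trace pairing embeds the $R$-span of $r_\fp(\Gamma)$ in a finite free $R$-module. So each of $r_\fp$, $\fl_\fp$ and $\fl_\fp(1)$ has a finite $\Gamma$-stable $R$-lattice $M_0$, with continuous action on the $L$-vector spaces $M_0/\m_R^kM_0$. For such a module $M=M_0\otimes\cK$, cohomology means that of $M_0$, tensored with $\cK$. Write $h^1_S(M)$ for the dimension of the space of classes in $H^1(\Gamma,M)$ which are trivial on $G_v$ for all $v\in S$. Define $h^1_Q(M)$ in the same way, using the groups $G_\bq$ for $\bq\in Q$.

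\begin{lemma}\label{lem:GW}
\begin{itemize}
\item[(i)] We have
\[
h_S^1(\fl_\fp)=h_Q^1(\fl_\fp(1))+h^0(\Gamma,\fl_\fp)+ns-\sum_{v\in S}h^0(G_v,\fl_\fp).
\]
\item[(ii)] If $\fp\subset\fp'$, then $\dim\fl_\fp\geq\dim\fl_{\fp'}$. If equality holds, then $h_Q^1(\fl_\fp(1))\leq h_Q^1(\fl_{\fp'}(1))$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Omega=\Zp[\![\Gamma]\!]$. Consider the spaces of invariants under $\Gamma$ or a local group, and the spaces of cocycles equipped with trivialisations on given local groups. As $\Gamma$ is finitely generated, each has the form $\Hom_\Omega(P,M)$, for a finitely generated $\Omega$-module $P$ independent of $M$. If $M_0$ is free, this is the dual of the generic fibre of the finite $R$-module $M_0^*\otimes_\Omega P$. Hence:
\begin{itemize}
\item its dimension is upper semicontinuous on the locus where $M_0$ is free;
\item over a discrete valuation ring with uniformiser $t$, the length of $\Hom_\Omega(P,M_0/t^k)$ is $k\dim\Hom_\Omega(P,M)+O(1)$.
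\end{itemize}

For finite modules, the Greenberg--Wiles formula for almost all $\nu$ gives
\[
h_S^1(M)-h_Q^1(M^*(1))=h^0(\Gamma,M)-h^0(\Gamma,M^*(1))-\sum_{v\in S}h^0(G_v,M)+\sum_{\bq\in Q}h^0(G_\bq,M^*(1)),
\]
where $h$ denotes length. By the second remark, this extends to finite-dimensional $p$-adic representations, and then to lattices over $L'[\![t]\!]$ with $L'/L$ finite. By the first, it extends to $R$, on specialising to a sufficiently general point of dimension at most one.

Now $\fl_\fp^{\Gamma^1}$ consists of the block scalars, by Lemma \ref{lem:blocks}(iii), so $h^0(\Gamma,\fl_\fp(1))=0$. Also $h^0(G_\bq,\fl_\fp(1))=n$, because $G_\bq$ is abelian, lies in $\Gamma^1$, and contains an element with distinct eigenvalues. This gives (i).

For (ii), choose elements of $\Gamma^0$ forming a basis of $\fl_{\fp'}$. Their Gram determinant for $\tau$ is not in $\fp'$, so they are independent in $\fl_\fp$. If the dimensions agree, they form a basis of the $(A/\fp)_{\fp'}$-span of $r_\fp(\Gamma^0)$. This span is then a free lattice in $\fl_\fp$ which specialises to $\fl_{\fp'}$. We conclude by semicontinuity, since the $h^0$ terms for $\Gamma$ and the $G_\bq$ are the same at both primes.
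\end{proof}

Say that $\fp$ is \emph{unobstructed} if $h_Q^1(\fl_\fp(1))=0$. By Proposition \ref{prop:family}(iv), we can regard $\fp$ as a prime of $A_{Q'}$ for any $Q'\supset Q$.

\begin{proposition}\label{prop:TW}
Every $\fp\in\Spec A_Q$ is unobstructed in $\Spec A_{Q'}$ for some $Q'\supset Q$.
\end{proposition}

\begin{proof}
Write $\fl=\fl_\fp$, and let $\kappa$ be a cocycle representing a non-zero class in $H^1(\Gamma,\fl(1))$. The subgroup $\Gamma^0/\Gamma^1$ is central in $\Gamma/\Gamma^1$, and acts on $\fl^{\Gamma^1}(1)$ by the non-trivial character $\omega$. By inflation-restriction, $\kappa$ is therefore not a coboundary on $\Gamma^1$.

Consider the Zariski closure of $(\kappa,r_\fp)(\Gamma^1)$ in $\fl\rtimes\GL_n$. Its intersection $W$ with $\fl$ is non-zero, since otherwise $\kappa$ would be an algebraic cocycle of a reductive group. Let $H$ be the group of Lemma \ref{lem:blocks}(iii). Its centre acts trivially on $\fl$, so the $H$-module $W$ has a non-zero vector $w$ of weight zero.

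Let $\cG$ be the identity component of the closure of $(\kappa,r_\fp,\rho)(\Gamma^1)$. Consider the following two open conditions on $(m,h,h')\in\cG$:
\begin{itemize}
\item $h'$ has distinct eigenvalues;
\item $h$ has distinct eigenvalues, and $m\notin(h-1)\fl$.
\end{itemize}
The first holds somewhere, by Lemma \ref{lem:blocks}(ii). If $\rho(\sigma)$ has distinct eigenvalues then so does $r_\fp(\sigma)$, so the maximal torus of $H$ contains an element $h$ with distinct eigenvalues. As $w\notin(h-1)\fl$, and we may add $w$ to $m$, the second condition also holds somewhere. Hence both hold for some $\sigma\in\Gamma^1$.

By Chebotarev there is a new Taylor--Wiles prime $\bq$ whose Frobenius elements tend to $\sigma$. A class for $\Gamma_{Q\cup\bq}$ which is trivial at $\bq$ is inflated from $\Gamma_Q$, and $\kappa$ is non-trivial at $\bq$. So adding $\bq$ decreases $h^1_Q(\fl(1))$ whenever this is non-zero. Repeating gives the result.
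\end{proof}

\subsection{The dimension bound}

If $\fp\in Z$, then by Proposition \ref{prop:family}(iii) the representation $r_\fp|_{G_v}$ is an unramified twist of one of the form \eqref{eq:shape}. It thus has extension classes $*_c=(a,b)\in\cK^2$, defined up to scaling.

\begin{proposition}\label{prop:dim}
Let $\fp\in Z$ be unobstructed, with $k$ blocks. Then
\[
\dim A/\fp\leq ns-\ell-(g-1)(k-1).
\]
Suppose $k=1$, and that for some $v|p$ and $c$ the class $*_c$ has $a=0$ (respectively $a=b=0$). Then the bound improves by $1$ (respectively $2$).
\end{proposition}

\begin{proof}
Write $r=r_\fp$ and $\fl=\fl_\fp$. The continuous $L$-derivations of $R$ span a $\cK$-vector space of dimension $\dim A/\fp$. In a basis adapted to the blocks, each derivation $\partial$ gives a cocycle $\partial r\cdot r^{-1}$ valued in $\fl$. If it is a coboundary then $\partial\tau=0$, so $\partial=0$. Let $D_v$ be the image of these classes in $H^1(G_v,\fl)$. By Lemma \ref{lem:GW}(i), and since $h^0(\Gamma,\fl)\leq k$,
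\begin{equation}\label{eq:count}
\dim A/\fp\leq k+ns+\sum_{v\in S}\big(\dim D_v-h^0(G_v,\fl)\big).
\end{equation}
Write $\dim\fl=2u+n$. We bound each term of the sum.

\emph{Infinite places.} Here $D_v=0$. The trace of complex conjugation on $\fl$ is a sum of squares, one for each block that it fixes. So $h^0(G_v,\fl)\geq\frac12\dim\fl$, and the term is at most $-u-\lceil n/2\rceil$.

\emph{Finite places $v\nmid p$.} An open subgroup of inertia acts through a single unipotent element, which is conjugate to a matrix over $\Q$. So our classes vanish on this subgroup, as $\fl$ is a direct summand of $\mathfrak{gl}_n$. They are therefore unramified, and the term is at most $0$.

\emph{Places $v|p$.} Choose the basis in each block so that $G_v$ acts through a Borel subalgebra $\fb\subset\fl$, with nilradical $\fn$ of dimension $u$. The diagonal is constant up to a scalar unramified character. So our cocycles lie in the sum of $Z^1(G_v,\fn)$ and the line of unramified scalar homomorphisms.

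The constituents of $\fn$ are characters $\omega^j$ with $j\geq1$, and at most $n-k$ of them have $j=1$. The space $Z^1(G_v,\omega^j)$ has dimension $3$ if $j=1$, and $2$ otherwise. So the cocycles lie in a space of dimension at most $2u+n-k+1$. This space contains the coboundaries of $\fb$, which have dimension at least $u+n-h^0(G_v,\fl)$. Hence the term is at most $u+1-k$.

Adding up, \eqref{eq:count} is at most $k+ns+g(1-k-\lceil n/2\rceil)$, which is the stated bound.

Finally let $k=1$. The $(c,c+1)$ entry of $\partial r\cdot r^{-1}$ is a cocycle with class $(\partial a,\partial b)$. The same entry of a coboundary of $\fb$ has class a multiple of $(a,b)$. If $a=0$, or $a=b=0$, these entries lie in a subspace of $Z^1(G_v,\omega)$ of dimension $2$, or $1$, rather than $3$.
\end{proof}

\section{Irreducibility and monodromy}\label{sec:mono}

We now prove Theorem \ref{thmA}. We start with the points that have a single block.

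\begin{proposition}\label{prop:irred}
If $\fp'\in Z_Q$ has one block, then $*_c$ is non-crystalline for $r_{\fp'}|_{G_v}$, for all $v|p$ and all $c$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:TW} we may assume $\fp'$ is unobstructed. By Lemma \ref{lem:GW}(ii), every prime contained in $\fp'$ then has one block and is unobstructed. Let $\fp_0\subset\fp'$ be a minimal prime of $A$, and let $R=(A/\fp_0)_{\fp'}$.

The $R$-span of $r_{\fp_0}(\Gamma)$ is free of rank $n^2$, as in the proof of Lemma \ref{lem:GW}(ii). It contains the $n$ eigenprojectors of $\gamma_v$, and its reduction is a central simple algebra. So $r_{\fp_0}$ has a model over $R$ in which $\gamma_v$ is diagonal, and then $G_v$ is upper triangular. Write $\chi_{v,c}/\chi_{v,c+1}=\exp(Y\ord_p+X\log_p)$, so that $X=X_{v,c}-X_{v,c+1}$. By Lemma \ref{lem:bcgs}, the $(c,c+1)$ entry gives $a,b\in R$ with
\[
aY+bX=0,
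\]
and $(a,b)$ specialises to $*_c$ at each point of $Z\cap\Spec R$.

Suppose that $a$ vanishes at $\fp'$. Let $\fp_1\subset\fp'$ be minimal over $\fp_0$ and $a$. Let $\fp\subset\fp'$ be minimal over $\fp_1$ and all the weight variables, so that $\fp\in Z$. By Proposition \ref{prop:family}(i) and Krull's theorem, $\dim A/\fp_1\geq gn+ns-\ell-1$. Also $bX\in\fp_1$, which leaves two cases.
\begin{itemize}
\item If $X\in\fp_1$, only $gn-1$ further equations are needed to cut out $\fp$. So $\dim A/\fp\geq ns-\ell$, and $a=0$ at $\fp$.
\item If $b\in\fp_1$, then $\dim A/\fp\geq ns-\ell-1$, and $a=b=0$ at $\fp$.
\end{itemize}
Both contradict Proposition \ref{prop:dim}.
\end{proof}

\begin{proposition}\label{prop:oneblock}
If $g\geq3$, then for every $Q$, every point of $Z_Q$ has one block.
\end{proposition}

\begin{proof}
Suppose not. Among all pairs $(Q,\fp')$ where $\fp'\in Z_Q$ has several blocks, choose one with $\dim\fl_{\fp'}$ maximal. Enlarging $Q$, we may assume $\fp'$ is unobstructed. Let $\fp\subset\fp'$ be a point of $Z$ with several blocks. By maximality and Lemma \ref{lem:GW}(ii), $\fp$ is unobstructed. As $g\geq3$, Proposition \ref{prop:dim} gives
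\begin{equation}\label{eq:codim2}
\dim A/\fp\leq ns-\ell-2.
\end{equation}

Let $\fp_0\subset\fp'$ be a generic point of $Z$. By Proposition \ref{prop:family}(i), $\dim A/\fp_0\geq ns-\ell$. Take the integral closure of $A/\fp_0$ in a finite extension of its fraction field over which $r_{\fp_0}$ is defined, and let $R$ be its localisation at a prime above $\fp'$. By \eqref{eq:codim2}, each prime of $R$ of height at most one lies over a point with one block. Proposition \ref{prop:irred} applies to all these points.

Fix $v|p$. Choose an eigenbasis for $r_{\fp_0}(\gamma_v)$, scaled so that every $*_c$ has first coordinate $a=1$. This determines the basis up to a common scalar. Let $\mathfrak P\subset R$ have height one, and choose a $\Gamma$-stable lattice over the discrete valuation ring $R_{\mathfrak P}$. The lattice has a basis of eigenvectors for $\gamma_v$. Its reduction is irreducible, so is the representation attached to $\mathfrak P$. By Proposition \ref{prop:irred}, the coordinates $a$ in this basis are units. So the lattice is homothetic to the span of our normalised basis.

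It follows that the matrix entries of $r_{\fp_0}$ in the normalised basis lie in $\bigcap_{\mathfrak P}R_{\mathfrak P}=R$. Reduce modulo the maximal ideal of $R$. We obtain a representation with semisimplification $r_{\fp'}$, in which every $*_c$ is non-zero. Its only $G_v$-stable subspaces are therefore the steps of the standard flag. As $\fp'$ has several blocks, some proper non-zero step is $\Gamma^0$-stable. This contradicts Lemma \ref{lem:blocks}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Choose a totally real cyclic cubic extension of $F$ in which the places above $p$ split. The base change of $\pi$ \cite{AC89} has trivial weight and is Steinberg above $p$, so it is cuspidal. The theorem for the base change implies the theorem for $\pi$, so we may assume $g\geq3$. Apply Propositions \ref{prop:oneblock} and \ref{prop:irred} to the closed point of $Z_\varnothing$. The first gives (i), as the Zariski closure of $\rho(G_{F'})$ is connected. The second gives (ii).
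\end{proof}

\section{The Benois--Colmez--Greenberg--Stevens formulae}\label{sec:bcgs}

Now let $F=\Q$. By Theorem \ref{thmA}, the closed point of $\Spec A$ has one block. By Proposition \ref{prop:TW} we can fix $Q$ so that it is unobstructed. Then every point has one block and is unobstructed, so Proposition \ref{prop:dim} gives $\dim Z\leq ns-\ell$. With Proposition \ref{prop:family}(i), we get
\begin{equation}\label{eq:NAL}
\dim A=n+ns-\ell=\dim\Lambda-\ell.
\end{equation}
This is the patched analogue of the non-abelian Leopoldt conjecture.

For a tangent vector $\mathsf v\colon A\to L[\epsilon]$, write the specialisation of $\chi_p$ as $1+\epsilon\lambda_{\mathsf v}$, where $\lambda_{\mathsf v}\in\Hom_{\rm cts}(T(\Qp),L)$.

\subsection{The Galois formula}

The next result replaces hypothesis (b) of the introduction.

\begin{proposition}\label{prop:galois}
For every $c$ there is a tangent vector $\mathsf v$ such that $\lambda_{\mathsf v}\circ\alpha_c^\vee$ spans $\bL_c^{\rm FM}(\pi)$.
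\end{proposition}

\begin{proof}
Let $\fb=\mathfrak t\oplus\fn$ be the Borel subalgebra of $\mathfrak{gl}_n$ given by \eqref{eq:shape}. We have $H^2(G_p,\mathfrak t)=0$, and $H^2(G_p,\fn)=L^{n-1}$ with one coordinate for each simple root. The connecting map $H^1(G_p,\mathfrak t)\to H^2(G_p,\fn)$ sends $\lambda$ to $((\lambda\circ\alpha_c^\vee)(*_c))_c$, up to sign. It is surjective, since every $*_c$ is non-zero. So $H^2(G_p,\fb)=0$. The ring $R_p$ classifying lifts of $\rho|_{G_p}$ which preserve a full flag is therefore a power series ring over $L$, of dimension $n^2+\dim\fb$. The kernel of the connecting map also shows that $R_p$ has a tangent vector whose diagonal part $\lambda$ has $\lambda\circ\alpha_c^\vee$ spanning $\bL_c^{\rm FM}(\pi)$. It remains to realise this vector on $A$.

Let $m$ be the number of finite places in $S$. Let $R'$ be the completed tensor product of the lifting rings of $\rho|_{G_v}$ at the finite places $v\neq p$ of $S$. Each factor has dimension $n^2$ \cite{BG19}. As $\rho$ is absolutely irreducible, $\tau$ is the trace of a deformation of $\rho$ to $A$. Adding framings at the finite places of $S$ gives a power series ring $A^\square$ over $A$ in $n^2m-1$ variables. It is an algebra over $R_p\widehat\otimes R'$, by Proposition \ref{prop:family}(ii).

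Since $A$ is generated by traces, the usual tangent space computation shows that $A^\square$ is a quotient of $R_p\widehat\otimes R'[\![y_1,\dots,y_h]\!]$. By Lemma \ref{lem:GW}(i) we can take
\[
h=h_S^1(\mathfrak{gl}_n)+\sum_{v\in S,\ v\neq\infty}h^0(G_v,\mathfrak{gl}_n)-1=ns-h^0(G_\infty,\mathfrak{gl}_n)\leq ns-\dim\fn-\ell-1.
\]
So this ring has dimension at most $n^2m-1+n+ns-\ell$, which equals $\dim A^\square$ by \eqref{eq:NAL}. Hence $\Spec A^\square$ contains one of its irreducible components. As $R_p$ is a power series ring, that component is defined by a minimal prime of $R'$. So there is a map $A^\square\to R_p$ of $R_p$-algebras, and every tangent vector of $R_p$ arises from $A$.
\end{proof}

\subsection{The automorphic formula}

\begin{proposition}\label{prop:aut}
For every tangent vector $\mathsf v$, every $c$ and every $r$, we have $\lambda_{\mathsf v}\circ\alpha_c^\vee\in\bL_c^{r,\varepsilon}(\pi)$.
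\end{proposition}

\begin{proof}
We first argue as in \cite[Thm.\ 4.9]{HT17}. By \eqref{eq:NAL} and \cite[Lem.\ 6.2]{CG18}, $\cC$ has cohomology only in degree $q+\ell$. By Fact \ref{facts}(D), its minimal model ends in $\Lambda^\ell\to\Lambda$. So this cohomology is $\mathbb T=\Lambda/J$, where $J$ has $\ell$ generators and height $\ell$. The generators form a regular sequence, and $A$ is the reduced quotient of $\mathbb T$.

The $U_i$ act on $\mathbb T$ by scalars. So $\mathbb T=\Lambda'/J'$ with $J'$ generated by a regular sequence, and $\cC\simeq\mathbb T[-q-\ell]$ as a complex of $\Lambda'$-modules. If $W$ is a $\mathbb T$-module, the Koszul resolution of $\mathbb T$ shows that ${\rm Tor}_i^{\Lambda'}(\mathbb T,W)$ is a sum of copies of $W$, functorially in $W$. By \eqref{eq:koszul}, each functor
\[
W\longmapsto H^j\big(\cH_Q(\Ind_{\overline B}^GW^*)\big)
\]
is therefore exact on $\mathbb T$-modules of finite length. Apply this to $0\to L\to L[\epsilon]\to L\to0$, with the module structure given by $\mathsf v$. We find that $\cH_Q$ gives zero connecting maps for the extension
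\[
0\to I\to\Ind_{\overline B}^G(1+\epsilon\lambda_{\mathsf v})\to I\to0.
\]
Here each $\delta\in\Delta$ acts on the middle term by a scalar in $1+\epsilon L$.

Pull back along $i_c\to I$ and push out along $I\to\St$. The result is $E_c(\lambda_{\mathsf v})$, and its connecting maps vanish too. On it $\epsilon$ acts through the composite $i_c\to I\to\St$, which is zero, so $\Delta$ acts trivially. Lemma \ref{lem:control} now identifies these connecting maps with the maps $H^j(\St)_\pi\to H^{j+1}(i_c)_\pi$ of \eqref{eq:E}. We conclude by Lemma \ref{lem:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Theorem \ref{thmA}(ii), $\bL_c^{\rm FM}(\pi)$ is a line not containing $\ord_p$. By Propositions \ref{prop:galois} and \ref{prop:aut}, it is contained in $\bL_c^{r,\varepsilon}(\pi)$ for every $r$. The latter space has dimension at most one, and the admissible sign $\varepsilon$ was arbitrary.
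\end{proof}

\end{document}
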